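# Ladders, guesses and cliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** We adapt D. T. Soukup's ladder constructions to two problems on graphs without large cliques, for which the known solutions need forcing or assumptions on cardinal arithmetic. First, we answer a 1967 question of P. Erdős and A. Hajnal in ZFC whenever $\mu<\operatorname{cf}\kappa$: there is a graph without $K_{\kappa^+}$ which has a monochromatic $K_\kappa$ in every edge colouring with $\mu$ colours. The same holds for hypergraphs. Second, we construct $K_4$-free graphs of arbitrarily large chromatic number whose triangle-free induced subgraphs are all 4-colourable. We also find a $K_4$-free graph of size and chromatic number $\omega_1$ whose triangle-free induced subgraphs are all countably chromatic.

## 1. Introduction

We write $G\to(K_\kappa)_\mu$ if every colouring of the edges of $G$ with $\mu$ colours has a monochromatic clique of size $\kappa$. By the theorems of Ramsey and of Erdős and Rado [5], every large enough complete graph has this property. Does the property force $G$ to contain a clique larger than the one we are looking for?

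In 1967, Erdős and Hajnal [4] asked whether such a $G$ can be chosen without cliques of size greater than $\kappa$. For finite $\kappa$ and $\mu$ the answer is yes, by J. Folkman [7] for two colours and by J. Nešetřil and V. Rödl [11] in general. For infinite parameters, a positive answer is consistent by work of S. Shelah [14] and of P. Komjáth and Shelah [10]; these proofs use forcing.

The best ZFC bound known to us for infinite cliques comes from S. Todorcevic's partition calculus for trees [16]. For regular $\kappa$ and $\mu<\kappa$, it gives a comparability graph $G\to(K_\kappa)_\mu$ whose cliques have size at most $2^{<\kappa}$. This is optimal only if $2^{<\kappa}=\kappa$. For instance, it answers the question for $\kappa=\omega_1$ and $\mu=\omega$ under the Continuum Hypothesis.

Our main result, Theorem 3.4, gives the optimal bound in ZFC for every infinite $\kappa$ and every $\mu<\operatorname{cf}\kappa$, and for hypergraphs of every finite uniformity. In particular, there is a graph without $K_{\omega_2}$ which has an uncountable monochromatic clique in every countable edge colouring, whatever the size of the continuum. We do not settle the range $\mu\ge\operatorname{cf}\kappa$, which includes the well known case $\kappa=\mu=\omega$.

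The method comes from Soukup [15]. He builds a graph by providing, in advance, a vertex for every possible guess at a colouring. The lower neighbours of this vertex, its *ladder*, are selected greedily. The selection succeeds because the vertex on top is itself a candidate at the relevant step. We run this argument for edge colourings. Each step of the ladder now holds one vertex for every guess at the colours of the edges going down, and a coherence condition keeps the cliques short.

The second half of the paper concerns vertex colourings. Must a $K_4$-free graph of large chromatic number have a triangle-free *induced* subgraph of large chromatic number? For uncountable chromatic number, Komjáth and Shelah [9] obtained a counterexample of size $\omega_1$ by forcing. The finite question was answered negatively by Carbonero, Hompe, Moore and Spirkl [2], and their construction was extended in [1] and, to arbitrary excluded graphs, in [8].

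We settle the infinite question in ZFC. In Section 4, we combine a version of Soukup's sparse ladder systems with the arithmetic of [2, 8]. This gives counterexamples of arbitrarily large chromatic number in which the triangle-free induced subgraphs are even 4-colourable. In Section 5, a different construction gives a counterexample of size $\omega_1$. In both sections the triangle can be replaced by any finite graph with an edge. Section 6 discusses the limits of these results.

## 2. Preliminaries

For $1\le r<\omega$, an *$r$-graph* is a set of vertices together with a family of $r$-element subsets, called edges. A *clique* is a set all of whose $r$-element subsets are edges. The notation $G\to(K_\kappa)_\mu$ has the same meaning for $r$-graphs as for graphs.

It will be convenient to measure cliques by ordinals.

**Definition 2.1.** An $r$-graph with a well ordered vertex set is *$\tau$-bounded* if each of its cliques has order type at most $\tau$.

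If $\kappa$ is an infinite cardinal and $n<\omega$, then a $(\kappa+n)$-bounded $r$-graph has no clique of size $\kappa^+$. Our induction on the uniformity starts from the pigeonhole principle.

**Observation 2.2.** *Let $\kappa$ be an infinite cardinal and $\mu<\operatorname{cf}\kappa$. The 1-graph $\Gamma$ on $\kappa$ in which every singleton is an edge is $\kappa$-bounded, and $\Gamma\to(K_\kappa)_\mu$.*

For a graph $G$, we denote its chromatic number by $\operatorname{Chr}(G)$ and the supremum of the sizes of its cliques by $\operatorname{cl}(G)$. A graph is *$F$-free* if it has no induced subgraph isomorphic to $F$. The *odd girth* of a non-bipartite graph is the length of its shortest odd cycle.

## 3. Cliques and edge colourings

We show how to pass from $(r-1)$-graphs to $r$-graphs so that the partition property survives and the order type of cliques grows by at most one. Throughout the construction, fix $r\ge2$, a cardinal $\mu\geq 1$ and an $(r-1)$-graph $\Gamma$ on an infinite ordinal $\theta$. On a first reading, one may take $r=2$ and the 1-graph of Observation 2.2.

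By recursion on $j\le\theta$, define the cardinals
$$\sigma_j=|\theta|+\mu+\sup_{i<j}\lambda_i,\qquad \lambda_j=2^{\sigma_j},$$
and let $\lambda=\lambda_\theta$. We define levels $V_\alpha$ for $\alpha<\lambda^+$, together with a ladder $B^v$ for each vertex $v$. Let $V_{<\alpha}$ denote the union of the levels below $\alpha$.

**Definition 3.1.** A *ladder over $V_{<\alpha}$* is a sequence $B=(B_j:j<\theta)$ of possibly empty subsets of $V_{<\alpha}$, its *rungs*, such that for all $j<\theta$:

1. $|B_j|\le\lambda_j$;
2. if $u\in B_j$, then $B^u_i=B_i$ for all $i<j$;
3. if $u,u'\in B_j$, then $u$ lies in no rung of $B^{u'}$.

The level $V_\alpha$ consists of all triples $v=(\alpha,B,\xi)$, where $B$ is a ladder over $V_{<\alpha}$ and $\xi<\lambda^+$. For such a $v$, we put $B^v=B$.

The rungs below $j$ contain at most $\sigma_j$ vertices in total. Condition (2) gives:

$(*)$ if $u\in B_i$, $u'\in B_j$ and $i<j$, then $u$ is on a lower level than $u'$.

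In particular, the rungs of a ladder are pairwise disjoint.

For $j\le\theta$, let $L_j(B)$ be the family of all sets $\{u_1,\dots,u_{r-1}\}$ such that $u_k\in B_{i_k}$ for some edge $\{i_1<\dots<i_{r-1}\}$ of $\Gamma$ contained in $j$. This family depends only on $B\restriction j$.

Let $G$ be the $r$-graph on $V=\bigcup_{\alpha<\lambda^+}V_\alpha$ whose edges are the sets
$$e\cup\{v\},\qquad v\in V,\ e\in L_\theta(B^v).$$
Well order $V$ so that lower levels come first. The vertex $v$ is then the last element of the edge $e\cup\{v\}$.

The next two lemmas give the two properties we need.

**Lemma 3.2.** *If $\tau$ is infinite and $\Gamma$ is $\tau$-bounded, then $G$ is $(\tau+1)$-bounded.*

*Proof.* Let $K$ be a clique, let $t\in K$, and let $P$ be the set of predecessors of $t$ in $K$. It is enough to show that $P$ has order type at most $\tau$, so we may assume that $P$ is infinite.

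If $e$ is an $(r-1)$-element subset of $P$, then $e\cup\{t\}$ is an edge with last element $t$. Hence $e\in L_\theta(B^t)$. It follows that each $u\in P$ lies in a unique rung $B^t_{j(u)}$.

The map $u\mapsto j(u)$ is injective. Indeed, if $r\ge3$, then any two points of $P$ belong to a common $e$ as above, and the points of $e$ lie in different rungs. If $r=2$ and $u<u'$ are in $P$, then $\{u,u'\}$ is an edge, so $u$ lies in a rung of $B^{u'}$. Condition (3) now gives $j(u)\ne j(u')$.

By $(*)$, the map is order preserving. Its range is a clique of $\Gamma$, so $P$ has order type at most $\tau$. ∎

**Lemma 3.3.** *If $\kappa$ is infinite and $\Gamma\to(K_\kappa)_\mu$, then $G\to(K_\kappa)_\mu$.*

*Proof.* Let $f$ be a colouring of the edges of $G$ with $\mu$ colours. The *type* of a vertex $v$ is the function
$$L_\theta(B^v)\to\mu,\qquad e\mapsto f(e\cup\{v\}).$$
Call a triple $(\alpha,B,g)$ *frequent* if $\lambda^+$ many of the vertices $(\alpha,B,\xi)$ have type $g$. For a given ladder there are at most $\mu^{\sigma_\theta}\le\lambda$ possible types. So, whenever $B$ is a ladder over $V_{<\alpha}$, some triple $(\alpha,B,g)$ is frequent.

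We construct one particular ladder $B$, rung by rung. Suppose that $B_i$ has been defined for $i<j$. Call a function $h:L_j(B)\to\mu$ a *guess at $j$* if there is a frequent triple $(\alpha',B',g')$ with
$$B'\restriction j=B\restriction j\qquad\text{and}\qquad g'\restriction L_j(B)=h.$$
There are at most $\mu^{\sigma_j}\le\lambda_j$ guesses at $j$. For each guess $h$, fix one such triple $(\alpha_h,B^h,g_h)$. Let $U$ be the union of all rungs of all the ladders $B^h$, so that $|U|\le\lambda$. Since the triples are frequent, we can pick for each $h$ a vertex
$$v_{j,h}=(\alpha_h,B^h,\xi)\notin U$$
of type $g_h$. Put
$$B_j=\{v_{j,h}:h\text{ is a guess at }j\}.$$
Conditions (1) and (2) hold for this rung by construction, and (3) holds because $B_j\cap U=\emptyset$.

The completed sequence $B$ involves at most $\lambda$ vertices. It is therefore a ladder over $V_{<\alpha}$ for some $\alpha<\lambda^+$. Choose $g$ so that $(\alpha,B,g)$ is frequent.

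**Claim 3.3.1.** *There are vertices $v_j\in B_j$, for $j<\theta$, with the following property. If $\{i_1<\dots<i_{r-1}\}$ is an edge of $\Gamma$ and $i_{r-1}<j$, then $\{v_{i_1},\dots,v_{i_{r-1}},v_j\}$ is an edge of $G$ of colour $g(\{v_{i_1},\dots,v_{i_{r-1}}\})$.*

*Proof.* For every $j<\theta$, the triple $(\alpha,B,g)$ itself shows that $h=g\restriction L_j(B)$ was a guess at $j$. Let $v_j=v_{j,h}$. The ladder of $v_j$ agrees with $B$ below $j$, and the type of $v_j$ agrees with $g$ on $L_j(B)$. The set $\{v_{i_1},\dots,v_{i_{r-1}}\}$ belongs to $L_j(B)$, so the claim follows. ∎

Now colour each edge $\{i_1,\dots,i_{r-1}\}$ of $\Gamma$ by $g(\{v_{i_1},\dots,v_{i_{r-1}}\})$. There is a monochromatic clique $J$ of $\Gamma$ of size $\kappa$. The vertices $v_j$ are distinct, and by the claim $\{v_j:j\in J\}$ is a monochromatic clique of $G$. ∎

The main result follows by iterating the construction.

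**Theorem 3.4.** *Let $\kappa$ be an infinite cardinal, $1\le\mu<\operatorname{cf}\kappa$ and $2\le r<\omega$. There is a $(\kappa+r-1)$-bounded $r$-graph $G$ such that $G\to(K_\kappa)_\mu$. In particular, $G$ has no clique of size $\kappa^+$.*

*Proof.* Start with the 1-graph of Observation 2.2 and apply Lemmas 3.2 and 3.3 $r-1$ times. After each step, identify the well ordered vertex set with an ordinal. ∎

**Corollary 3.5.** *For every infinite cardinal $\mu$, there is a graph $G$ without $K_{\mu^{++}}$ such that $G\to(K_{\mu^+})_\mu$.*

## 4. Induced subgraphs and chromatic number

We turn to the second problem. In this section a ladder is simply a set of vertices.

**Definition 4.1.** Suppose that $V$ is divided into levels indexed by ordinals. A *ladder system* assigns to each $t\in V$ a set $C_t$ of vertices from lower levels. Define recursively
$$t^\downarrow=\{t\}\cup\bigcup\{s^\downarrow:s\in C_t\}.$$
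The system is *sparse* if, for every $t$, the sets $s^\downarrow$ with $s\in C_t$ are pairwise disjoint.

The construction below is of Zykov type (see [6, 17]). The dichotomy between covered and uncovered colours follows Section 5 of [15], where the case $\kappa=\omega$ is carried out on a tree.

**Lemma 4.2.** *For every infinite cardinal $\kappa$, there is a sparse ladder system on a set $V$ of size at most $2^\kappa$, with $\kappa^+$ levels, such that for every $f:V\to\kappa$ there are $t\in V$ and $s\in C_t$ with $f(s)=f(t)$.*

*Proof.* For $\alpha<\kappa^+$, let $V_\alpha$ consist of all pairs $t=(\alpha,C)$ such that $C\subseteq V_{<\alpha}$, $|C|\le\kappa$, and the sets $s^\downarrow$ with $s\in C$ are pairwise disjoint. Put $C_t=C$. By induction, $|V_\alpha|\le2^\kappa$ and $|t^\downarrow|\le\kappa$.

Given $f$, call a colour $\nu<\kappa$ *covered* if some set $Z_\nu$ of at most $\kappa$ vertices meets $t^\downarrow$ for every $t$ of colour $\nu$. Let $Z$ be the union of these sets over all covered colours. Running through the uncovered colours $\nu$ in increasing order, choose $s_\nu$ of colour $\nu$ so that $s_\nu^\downarrow$ is disjoint from $Z$ and from all earlier sets $s_{\nu'}^\downarrow$. This is possible because the set to be avoided has size at most $\kappa$.

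Let $C$ be the set of chosen vertices, take $\alpha<\kappa^+$ above the levels of all points of $Z\cup C$, and let $t=(\alpha,C)$. Then $t^\downarrow\cap Z=\emptyset$. Hence $\nu=f(t)$ is uncovered, and $s_\nu\in C_t$ has the same colour as $t$. ∎

Write $u\prec t$ if $u\in t^\downarrow\setminus\{t\}$. In a sparse system, there is then exactly one way to descend from $t$ to $u$ through ladders: the first step must go to the unique $s\in C_t$ with $u\in s^\downarrow$, and we proceed by induction. Let $d(u,t)$ be the number of steps. Uniqueness gives
$$d(u,w)=d(u,v)+d(v,w)\qquad\text{whenever }u\prec v\prec w.$$

For the rest of this section and the next, fix a graph $F$ on $\{0,\dots,n-1\}$ with at least one edge. Following [8], we encode $F$ by a set of differences. Let
$$M=n+2,\qquad a_i=M^{i+1},\qquad N=a_{n-1},\qquad Q=\{a_j-a_i:i<j,\ ij\in E(F)\}.$$
The elements of $Q$ are positive multiples of $M$ smaller than $N$.

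**Lemma 4.3.**

1. *Let $\ell<M$, and suppose that $\sum_{k=1}^{\ell}(a_{j_k}-a_{i_k})=0$, where $i_k\ne j_k$ for all $k$. Then the $\ell$ arcs $i_k\to j_k$ can be partitioned into directed cycles.*
2. *For $i<j$, we have $a_j-a_i\in Q$ if and only if $ij\in E(F)$.*
3. *If $b_1,\dots,b_k\in Q$ and $b_v-b_u\in Q$ for all $u<v$, then $\operatorname{cl}(F)\ge k+1$.*

*Proof.* (1) The coefficient of $a_i$ in the sum is the indegree of $i$ minus its outdegree, and has absolute value less than $M$. If some coefficient were nonzero, the one with least index would be divisible by $M$, which is impossible. So every indegree equals the corresponding outdegree, and the arcs split into directed cycles.

(2) By (1) with $\ell=2$, different pairs $i<j$ give different values of $a_j-a_i$.

(3) Write $b_u=a_{j_u}-a_{i_u}$, where $i_u<j_u$ are adjacent in $F$. For $u<v$, we have $b_v-b_u=a_j-a_i$ for some edge $ij$ of $F$. By (1), the arcs $i_v\to j_v$, $j_u\to i_u$ and $j\to i$ form a directed triangle. Thus the pairs $(i_u,j_u)$ and $(i_v,j_v)$ agree in exactly one coordinate, and their other coordinates are adjacent in $F$.

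Distinct pairs, any two of which agree in a coordinate, must all agree in the same coordinate. The common value and the $k$ remaining values form a clique. ∎

**Theorem 4.4.** *There is a finite number $c(F)$ with the following property. For every infinite cardinal $\kappa$, there is a graph $G$ of size at most $2^\kappa$ such that $\operatorname{Chr}(G)=\kappa^+$, $\operatorname{cl}(G)=\operatorname{cl}(F)$, and every $F$-free induced subgraph of $G$ is $c(F)$-colourable. One can take $c(K_3)=4$.*

*Proof.* Take the ladder system of Lemma 4.2. Fix a prime $p>2N$ and some $q_0\in Q$. For $u\prec v$, let the *label* $\ell(u,v)\in\{0,\dots,p-1\}$ be the residue of $q_0\,d(u,v)$ modulo $p$. Labels add modulo $p$ along chains. Join $u\prec v$ in $G$ if $\ell(u,v)\in Q$.

Each $s\in C_t$ is joined to $t$, so $\operatorname{Chr}(G)>\kappa$. The levels are independent, so $\operatorname{Chr}(G)=\kappa^+$.

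A finite clique of $G$ is a chain $v_0\prec\dots\prec v_k$. Put $b_u=\ell(v_0,v_u)\in Q$ for $1\le u\le k$. For $u<w$, the number $b_w-b_u$ is congruent to an element of $Q$ modulo $p$. Since $p>2N$, it equals that element. Lemma 4.3(3) gives $\operatorname{cl}(G)\le\operatorname{cl}(F)$.

**Claim 4.4.1.** *Let $q\in Q$. Any chain $w_0\prec\dots\prec w_{np-1}$ whose consecutive pairs all have label $q$ contains an induced copy of $F$.*

*Proof.* Since $q$ is invertible modulo $p$, for each $i<n$ we can choose $m_i$ with $ip\le m_i<(i+1)p$ and $m_iq\equiv a_i\pmod p$. For $i<j$, we get $\ell(w_{m_i},w_{m_j})=a_j-a_i$. Apply Lemma 4.3(2). ∎

Suppose that $X$ induces an $F$-free subgraph. For $v\in X$ and $q\in Q$, let $h_q(v)$ be the largest number of vertices in a chain in $X$ which ends at $v$ and whose consecutive pairs have label $q$. By the claim, $h_q(v)<np$. If $u\prec v$ are in $X$ and $\ell(u,v)=q$, then $h_q(u)<h_q(v)$. So $v\mapsto(h_q(v):q\in Q)$ is a proper colouring, and we can take $c(F)=(np)^{|Q|}$. As $G$ has no finite colouring, it contains $F$, and so $\operatorname{cl}(G)=\operatorname{cl}(F)$.

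For $F=K_3$, use instead the rule of [2]: join $u\prec v$ if $d(u,v)$ is not divisible by 3, and label the edge by its residue. The chromatic number is again $\kappa^+$. Among any four points of a chain, two are at a distance divisible by 3, so $G$ is $K_4$-free. If $u\prec v\prec w$ and the two consecutive pairs have the same nonzero label, then $u,v,w$ form a triangle. On a triangle-free set, therefore, $h_1$ and $h_2$ take only the values 1 and 2, and four colours suffice. ∎

Disjoint unions of these graphs give examples whose chromatic number is any prescribed uncountable limit cardinal.

## 5. An example of least possible size

The Komjáth–Shelah graph has only $\omega_1$ vertices, whereas Theorem 4.4 provides a graph of size continuum. We now reach the smaller size in ZFC, at the price of replacing $c(F)$ by an infinite bound. The graph is a union of finitely many of the generalized Specker graphs of Erdős and Hajnal [3], with shifts taken from $Q$.

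**Theorem 5.1.** *For every infinite cardinal $\kappa$, there is a graph $G$ with $|G|=\operatorname{Chr}(G)=\kappa^+$ and $\operatorname{cl}(G)=\operatorname{cl}(F)$ such that every $F$-free induced subgraph of $G$ is $\kappa$-colourable. If $F$ is not bipartite, then $G$ has the same odd girth as $F$.*

*Proof.* Let $m=4MN$, and let $V$ be the set of increasing sequences $x=(x_0,\dots,x_{m-1})$ in $\kappa^+$. For $1\le q<N$, write $x\to_qy$ if
$$x_{i+q}<y_i<x_{i+q+1}\qquad\text{whenever }i+q+1<m.$$
This implies $x_0<y_0$, and $q$ is determined by $x$ and $y$. Join $x$ and $y$ in $G$ if $x\to_qy$ for some $q\in Q$. The *shift* of this edge is $q$ when it is traversed from $x$ to $y$, and $-q$ in the other direction.

**Claim 5.1.1.** *The shifts along a closed walk of length $\ell<M$ add up to $0$.*

*Proof.* If the step from $x$ to $y$ has shift $s$ and $N\le i<m-N$, then the definition gives
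$$x_{i+s-1}<y_i<x_{i+s+1}.$$
Let the walk start and end at $x$, and let $S$ be the sum of its shifts. Apply these inequalities $\ell$ times, beginning with $i=2MN$. Each application changes the index by at most $N$, so all indices stay between $MN$ and $3MN$. We obtain
$$x_{i+S-\ell}<x_i<x_{i+S+\ell}.$$
Thus $|S|<\ell<M$. Since $M$ divides $S$, we have $S=0$. ∎

List a finite clique as $x^0,\dots,x^k$ in increasing order of first coordinates, and let $x^0\to_{b_u}x^u$. The claim, applied to triangles, gives $b_v-b_u\in Q$ for $u<v$. Hence $\operatorname{cl}(G)\le\operatorname{cl}(F)$ by Lemma 4.3(3).

Next, suppose that $G$ has an odd cycle of length $\ell\le n$. By the claim and Lemma 4.3(1), the $\ell$ oriented edges of $F$ given by its shifts split into directed cycles. One of these has odd length, so $F$ has an odd cycle of length at most $\ell$. The assertions on cliques and odd girth will therefore follow once we know that $G$ contains $F$.

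Given $X\subseteq V$, we define by downward recursion when an increasing sequence $s$ of length at most $m$ is *$X$-large*. A sequence of length $m$ is $X$-large if it belongs to $X$. A shorter sequence is $X$-large if $\kappa^+$ many of its one-point extensions are $X$-large. Call $X$ *fat* if the empty sequence is $X$-large.

**Claim 5.1.2.** *Every fat set contains an induced copy of $F$.*

*Proof.* We construct $x^0,\dots,x^{n-1}\in X$ by choosing their coordinates $x^j_i$ in the lexicographic order of the pairs $(i+a_j,j)$. For fixed $j$, they are chosen in the order of $i$. Take each new coordinate above all those chosen before, and so that the current initial segment of $x^j$ remains $X$-large.

If $j<l$ and $q=a_l-a_j$, then the order of the choices gives $x^j\to_qx^l$. By Lemma 4.3(2), these two vertices are adjacent exactly when $jl\in E(F)$. ∎

**Claim 5.1.3.** *Every set which is not fat is $\kappa$-colourable.*

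*Proof.* Let $X$ be such a set. For each sequence $s$ of length less than $m$ which is not $X$-large, choose $g(s)<\kappa^+$ above every $\alpha$ for which $s^\frown\alpha$ is $X$-large. Let $C$ be the club of all $\delta<\kappa^+$ such that $g(s)<\delta$ whenever $g(s)$ is defined and all entries of $s$ are below $\delta$. Put
$$\beta(\alpha)=\sup\bigl(C\cap(\alpha+1)\bigr).$$
The fibres of $\beta$ have size at most $\kappa$. Fix $e:\kappa^+\to\kappa$ which is injective on each fibre, and fix distinct functions $\rho_\gamma:\kappa\to2$ for $\gamma<\kappa^+$.

For each $x\in X$, there is $i<m$ such that $x\restriction(i+1)$ is $X$-large and $x\restriction i$ is not. Then $x_i<g(x\restriction i)$. Consequently, $X$ is the union of the sets
$$X_0=\{x\in X:x_0<g(\emptyset)\},\qquad X_i=\{x\in X:\beta(x_{i-1})=\beta(x_i)\}\quad(0<i<m).$$
The map $x\mapsto x_0$ colours $X_0$ properly with at most $\kappa$ colours. Since $Q$ is finite, it remains to fix $i>0$ and $q\in Q$, and to find a $\kappa$-colouring of $X_i$ which separates $x$ from $y$ whenever $x\to_qy$.

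Let $x,y\in X_i$ with $x\to_qy$.

- If $i>q$, put $u=i-q-1$ and $v=i$. Then $x_{i-1}<y_u<x_i$.
- If $i\le q$, put $u=i$ and $v=i+q$. Then $y_{i-1}<x_v<y_i$.

In either case, $u$ and $v$ depend only on $i$ and $q$, and
$$\beta(x_v)=\beta(y_u),\qquad x_u<y_u.\tag{$\dagger$}$$

If $\beta(x_u)=\beta(x_v)$, give $x$ the colour $(0,e(x_u))$. Otherwise, let $\Delta$ be the first point at which $\rho_{\beta(x_u)}$ and $\rho_{\beta(x_v)}$ differ, and give $x$ the colour $(1,\Delta,\rho_{\beta(x_u)}(\Delta))$.

Suppose that $x\to_qy$ receive the same colour. If it is of the first kind, then by $(\dagger)$ the ordinals $x_u$ and $y_u$ are distinct points in one fibre of $\beta$. This contradicts the choice of $e$. If it is of the second kind, then
$$\rho_{\beta(y_u)}(\Delta)=\rho_{\beta(x_v)}(\Delta)\ne\rho_{\beta(x_u)}(\Delta),$$
which is again a contradiction. ∎

The last two claims show that every $F$-free induced subgraph is $\kappa$-colourable.

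Finally, suppose that $V$ is partitioned into at most $\kappa$ classes. By downward induction on the length and the regularity of $\kappa^+$, every increasing sequence of length at most $m$ is $X$-large for some class $X$. So one class is fat and contains an induced copy of $F$. It follows that $G$ contains $F$, and that $\operatorname{Chr}(G)=\kappa^+$. ∎

**Corollary 5.2.** *There is a $K_4$-free graph of size and chromatic number $\omega_1$ in which every uncountably chromatic induced subgraph contains a triangle.*

## 6. Remarks

The word *induced* cannot be dropped from Theorem 4.4. This is shown by the infinite form of an argument of Rödl [12], which we include for comparison (see also [9]).

**Proposition 6.1.** *If $\kappa$ is infinite, $G$ is $K_4$-free and $\operatorname{Chr}(G)>2^\kappa$, then $G$ has a triangle-free subgraph of chromatic number greater than $\kappa$.*

*Proof.* Neighbourhoods in $G$ are triangle-free, so we may assume that the neighbourhood of each vertex $t$ has a proper colouring $c_t$ with $\kappa$ colours. Order the vertices linearly, and put an edge $\{u,t\}$ with $u<t$ into class $c_t(u)$. Each class is triangle-free, because the two edges at the last vertex of a triangle lie in different classes. If all $\kappa$ classes were $\kappa$-colourable, the product of their colourings would give $\operatorname{Chr}(G)\le2^\kappa$. ∎

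The bound $c(K_3)=4$ cannot be lowered to 2. A. Scott and P. Seymour [13] proved that finite graphs of bounded clique number with no induced odd cycle of length at least five have bounded chromatic number. By compactness, every $K_4$-free graph of infinite chromatic number contains such an induced cycle. We do not know whether the best constant is 3 or 4.

For $\kappa=\omega_1$ and $\mu=\omega$, the graph of Theorem 3.4 has no clique of order type $\omega_1+2$. Our argument cannot do without uncountable cliques, even if we only want a monochromatic $K_\omega$. It needs $\omega_1$ nonempty rungs in order to repeat a colour, and any choice of one vertex from each of them is a clique. The following case of the Erdős–Hajnal question therefore remains open.

**Problem 6.2.** *Is there, in ZFC, a graph $G$ without uncountable cliques such that $G\to(K_\omega)_\omega$?*
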